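\documentclass[a4paper,11pt,leqno]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\addtocounter{section}{-1}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\gh}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\Inf}{\operatorname{Inf}}

\title{\large\textbf{LOCALITY OF THE CRITICAL LEVEL FOR PERCOLATION OF GAUSSIAN FREE FIELD LEVEL SETS}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the analogue of Schramm's locality conjecture for level-set percolation of the Gaussian free field: the critical level $h_*$ is a continuous function on the space of all transient vertex-transitive graphs. No assumption on growth, amenability or unimodularity is needed. Two such graphs which agree up to distance $R$ have critical levels within $O((\log R)^{-1/30})$ of each other. In particular, the critical level of a graph of large girth is close to that of the regular tree. The main step is a finite-size criterion for percolation which is uniform over all graphs of a given degree.
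\end{abstract}

\section{Introduction}

The excursion sets of the Gaussian free field are a standard testing ground for percolation theory beyond independence. Their study on $\mathbb Z^d$ goes back to \cite{LS} and \cite{BLM}, and the transition there is known to be non-trivial \cite{RS} and sharp \cite{DGRS}. In \cite{DR}, Drewitz and Rodriguez found the leading order of the critical level of $\mathbb Z^d$ as $d\to\infty$. They were guided by the idea that the threshold is settled at short distances, where the lattice resembles a tree, and they asked for a direct comparison with the tree. Behind this lies a general question: is the critical level determined by the local geometry of the graph?

For Bernoulli percolation on transitive graphs, this question is Schramm's locality conjecture \cite{BNP}. It was settled for abelian groups in \cite{MT}, for uniformly exponential growth in \cite{H1}, for polynomial growth in \cite{CMT}, and in general by Easo and Hutchcroft \cite{EH}. The free field poses an additional difficulty, because its law depends on the geometry at every scale. A graph can look like a tree up to a huge distance and like $\mathbb Z^3$ beyond, so that correlations are not summable although they decay exponentially in the local limit. Comparisons with the tree are available for finite expanders \cite{AC}. On $\mathbb Z^d$, a finite-size description of the critical level follows from \cite{DGRS}, whose proof uses the symmetries of the lattice. We know of no earlier locality theorem for the free field on general transitive graphs, and we prove one here.

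We turn to the precise statements. Let $\mathcal G_\Delta$ be the class of connected, simple, vertex-transitive graphs $G=(V,E)$ of degree $\Delta$ on which simple random walk is transient, and fix a root $o\in V$. The free field $\varphi=(\varphi_x)_{x\in V}$ is the centered Gaussian field with covariance
\begin{equation}
g(x,y)=\sum_{t\ge0}P^t(x,y),
\end{equation}
where $P$ is the transition matrix of the walk. An edge $\{x,y\}$ is open at level $h$ if $\varphi_x\wedge\varphi_y\ge h$. For $O\subset V$, let $\cC^h(O)\supset O$ be the set of vertices joined to $O$ by such edges. We set
\begin{equation}
\theta_n(h)=\PP[|\cC^h(o)|\ge n],\quad \theta(h)=\PP[|\cC^h(o)|=\infty],\quad h_*=\inf\{h:\theta(h)=0\},
\end{equation}
and indicate the graph when necessary. Our main result is the following.

\begin{theorem}\label{T:loc}
For every $\Delta$ there is $R_0$ such that the following holds. If $G,G'\in\mathcal G_\Delta$ have isomorphic rooted balls of radius $R\ge R_0$, and $\delta=300(\log R)^{-1/30}$, then
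\begin{equation}\label{E:loc}
|h_*(G)-h_*(G')|\le\delta,\quad\text{and}\quad \theta^{G'}(h-\delta)\ge\theta^G(h)-\delta\ \text{ for all }h\in\mathbb R.
\end{equation}
\end{theorem}

Thus $h_*(G_m)\to h_*(G)$ whenever transient transitive graphs $G_m$ converge locally to $G$, and $\theta^{G_m}\to\theta^G$ at every continuity point of $\theta^G$. (The limit is automatically transient, by \eqref{E:cubic} and \eqref{E:heat} below.) For example, if $G_m\in\mathcal G_\Delta$ has diverging girth, then $h_*(G_m)$ tends to the critical level of the $\Delta$-regular tree, which has a spectral characterization \cite{Sz}. This holds even when every $G_m$ has polynomial growth.

Theorem \ref{T:loc} follows from two bounds on $h_*$. In both, $G\in\mathcal G_\Delta$ is arbitrary and $C$ depends only on $\Delta$.

\begin{theorem}[Upper bound]\label{T:ub}
If $N\ge C$ and $\theta(h)\le e^{-N}$, then $h_*\le h+8N^{-2}$.
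\end{theorem}

\begin{theorem}[Lower bound]\label{T:lb}
Let $n\ge C$ be an integer, $N=\log n$, and suppose that $\theta_n(h)\ge\exp(-N^{1/30})$. Then $h_*\ge h':=h-200N^{-1/30}$. Moreover, for every finite non-empty $O\subset V$,
\begin{equation}\label{E:lb}
\PP[|\cC^{h'}(O)|<\infty]\le e^{2/n}\,\PP[|\cC^h(O)|<n]+e^{-N^2}.
\end{equation}
\end{theorem}

The two theorems also give a disconnection estimate in the whole supercritical phase: for every $s>0$,
\begin{equation}\label{E:disc}
\PP[|\cC^h(O)|<\infty]\le e^{-(\log|O|)^2},\quad\text{if } h\le h_*-s \text{ and } |O|\ge C(s).
\end{equation}
For Bernoulli percolation, optimal estimates of this type are proved in \cite{DERST}.

\medskip

Let us explain the proofs and their origins. Theorem \ref{T:ub} is the easier one. It uses the OSSS inequality \cite{OSSS} with a ghost field, as in \cite{H2}, and treats the long-range part of $\varphi$ in the spirit of \cite{Mu}.

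For Theorem \ref{T:lb}, we show that clusters of size $n$ reach size $n^2$ when the level is lowered by a negative power of $\log n$. At this scale, $\varphi$ can be replaced by a field of polylogarithmic range. We then add very sparse independent edges of comparable length, called \emph{links}, and mark vertices at rate $\gamma$. The goal is a differential inequality which trades $\gamma$ for links, in the manner of \cite{AB} and \cite{AG}. It requires that the cluster $X$ of $O$, when it contains no mark, touch the marked clusters $Y$ in many places.

To find such places, we repeatedly subdivide a path leading from $X$ to $Y$. We take this idea from the proof by Wu and Yang \cite{WY} that critical Bernoulli percolation on $\mathbb Z^d$ has no infinite cluster. Their subdivision step rests on an exact inequality for independent edges, which is not available here. Our substitute, Lemma \ref{L:chain}, is the main new ingredient. It is proved by opening at most two edges, chosen so that they can be recovered afterwards. It loses a large factor, and we compensate by cutting the path into very many pieces at once.

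Two further inputs are needed. First, certain balls must meet a large cluster with probability very close to one. This comes from hypercontractivity applied to a threshold level, following \cite{Ta} and \cite{MRV}. Second, links must be exchanged for a small change of level. This uses a bootstrap of local connection probabilities, related to arguments in \cite{Ce} and \cite{CMT}.

Section \ref{S:not} collects geometric facts and basic properties of the field. Theorem \ref{T:ub} is proved in Section \ref{S:ub}. Section \ref{S:lb} is devoted to Theorem \ref{T:lb}, and ends with the proofs of Theorem \ref{T:loc} and \eqref{E:disc}.

Throughout, $c$ and $C$ are positive constants which may change from line to line. They depend only on $\Delta$ and on any parameters displayed. The parameters $N$ and $n$ are always assumed to exceed such a constant.

\section{Notation and useful results}\label{S:not}

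We write $d$ for the graph distance, $B_r(x)$ for the closed ball, and $B_r=B_r(o)$. Let $Q=(I+P)/2$ and $q_t=Q^t(o,o)$, which is non-increasing in $t$. We refer to \cite[Chapter 8]{LP} for unimodularity and the mass-transport principle.

We use two consequences of the structure theory of Tessera and Tointon \cite{TT1,TT2}. First, transient transitive graphs have uniformly cubic growth:
\begin{equation}\label{E:cubic}
|B_r|\ge cr^3\quad\text{for all }r\ge1.
\end{equation}
Second, for every integer $D\ge1$ there is $r_0(D)$ such that
\begin{equation}\label{E:persist}
\text{if $|B_r|\le r^D$ for some $r\ge r_0(D)$, then $|B_s|\le C(D)s^D$ for all $s\ge r$.}
\end{equation}
Next,
\begin{equation}\label{E:nonuni}
\text{if $G$ is not unimodular, then }\|P\|_{\ell^2\to\ell^2}\le1-c.
\end{equation}
Indeed, the modular cocycle $\mathsf m(x,y)=|\mathrm{Stab}_y\,x|/|\mathrm{Stab}_x\,y|$ satisfies $\sum_{y\sim x}\mathsf m(x,y)=\Delta$. Its values on edges are ratios of integers at most $\Delta$, and are not all equal to $1$. Hence $u=\mathsf m(o,\cdot)^{1/2}$ satisfies $Pu\le(1-c)u$, and Schur's test applies. Finally,
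\begin{equation}\label{E:heat}
\text{if $|B_r|\ge ar^D$ for $1\le r\le R$, then $q_t\le C(a,D)t^{-D/2}$ for $1\le t\le R$.}
\end{equation}
If $G$ is unimodular, the boundary of a set $A$ has size at least $|A|/(2r)$ when $|B_r|\ge2|A|$, see \cite{LMS}, and \eqref{E:heat} follows from the heat kernel bound of \cite{MP}. Otherwise it follows from \eqref{E:nonuni}. In particular, $q_t\le Ct^{-3/2}$ for all $t\ge1$.

We now decompose the field, as in \cite{DGRSY} and \cite{DGRS}. Let $\Gamma(x,e)=(4\Delta)^{-1/2}1\{x\in e\}$, where $e$ ranges over oriented edges, so that $\Gamma\Gamma^{\mathsf T}=Q$. Put $A_t=2^{-1/2}Q^{t/2}$ for even $t$, and $A_t=2^{-1/2}Q^{(t-1)/2}\Gamma$ for odd $t$. Since $g=\frac12\sum_tQ^t=\sum_tA_tA_t^{\mathsf T}$, we can write
\begin{equation}
\varphi=\varphi^L+\psi^L,\qquad \varphi^L=\sum_{t\le L}A_tZ^t,\qquad \psi^L=\sum_{t>L}A_tZ^t,
\end{equation}
where the $Z^t$ are independent families of i.i.d.\ standard Gaussians. We denote the variables with $t\le L$ collectively by $(Z_i)$. Each is \emph{located} at its vertex, or at the tail of its edge. Then $\varphi^L_x$ depends only on variables located in $B_L(x)$.

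The matrix $A_t$ is non-negative, its row sums are equal and at most $\Delta$, and its column sums are at most $1$. In particular, Harris' inequality applies to increasing functions of $\varphi^L$. We write $\cC_L^h(O)$ for the clusters of $\varphi^L$. The remainder satisfies
\begin{equation}\label{E:sigma}
\sigma_L^2:=\mathrm{Var}(\psi_o^L)\le\sum_{t\ge1}\min(q_L,Ct^{-3/2})\le Cq_L^{1/3}\le CL^{-1/2}.
\end{equation}

\begin{lemma}\label{L:range} $(N\ge C)$
There is an integer $L\ge1$ with $\sigma_L\le N^{-3}$ such that either
\begin{itemize}
\item[\rm(a)] $L\le N^{1/30}$, or
\item[\rm(b)] $L\le N^{13}$, and $|B_s|\le Cs^{1260}$ for all $s\ge N$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $D=1260$. If $|B_r|>r^D$ whenever $r_0(D)\le r\le N^{1/30}$, take $L=\lfloor N^{1/30}\rfloor$. Then \eqref{E:heat} and \eqref{E:sigma} give $\sigma_L^2\le CL^{-D/6}\le CN^{-7}$. Otherwise take $L=\lfloor N^{13}\rfloor$, and use \eqref{E:persist} and \eqref{E:sigma}.
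\end{proof}

\begin{lemma}\label{L:trunc} $(N\ge C,\ \sigma_L\le N^{-3},\ \eps=N^{-1/30})$
For all integers $m\le e^{2N}$, all $h$ and all finite $O$,
\begin{equation}
\PP[|\cC_L^{h-\eps}(O)|<m]\le\PP[|\cC^h(O)|<m]+e^{-N^3},
\end{equation}
and the same holds with $\cC_L$ and $\cC$ exchanged.
\end{lemma}

\begin{proof}
Condition on $\varphi^L$. If $A=\cC_L^{h-\eps}(O)$ has fewer than $m$ vertices, and $\psi^L\le\eps$ on $A$ and its neighbors, then $\cC^h(O)\subset A$. For the other inequality we may assume $|O|<m$. If $|\cC_L^h(O)|\ge m$, select a set $A\supset O$ of $m$ vertices, each joined to $O$ by an open path within $A$. If $\psi^L\ge-\eps$ on $A$, then $A\subset\cC^{h-\eps}(O)$. In both cases, the condition on $\psi^L$ fails with probability at most $(\Delta+1)me^{-\eps^2N^6/2}\le e^{-N^3}$.
\end{proof}

Let $\Phi$ be the standard normal distribution function and $\mathsf I=\Phi'\circ\Phi^{-1}$. Since $\mathsf I''=-1/\mathsf I\le-2$, we have $\mathsf I(p)\ge p(1-p)$. For a function $f$ of independent coordinates, let $\Inf_i(f)=\EE|f-f^{(i)}|$, where $f^{(i)}$ is obtained by resampling coordinate $i$.

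\begin{lemma}\label{L:inf} $(L\ge1,\ b\in\mathbb R^V)$
Let $f$ be an increasing function of finitely many of the variables $1\{\varphi_x^L+b_x\ge h\}$. Then
\begin{equation}\label{E:inf}
\sum_i\Inf_i(f)\le4\Delta L\,|\partial_h\EE f|.
\end{equation}
Let $f'\ge f$ be another such function. If $J$ is an increasing event determined by $(Z_i)_{i\in I}$, with $I$ finite, and $f'=f$ on $J$, then
\begin{equation}\label{E:force}
\PP[J]\,\EE[f'-f]\le\sum_{i\in I}\Inf_i(f).
\end{equation}
\end{lemma}

\begin{proof}
By decomposing $f$ into its level sets, it suffices to prove \eqref{E:inf} for indicators. Let $p$ be the conditional mean of $f$ given all variables but $Z_i$. Then $\Inf_i(f)=2\EE[p(1-p)]\le2\EE[\mathsf I(p)]$, and $\EE[\mathsf I(p)]$ is the derivative of $\EE f$ with respect to the mean of $Z_i$. Raising all these means by $s$ raises $\varphi^L$ by a constant which is at most $\Delta(L+1)s$. This gives \eqref{E:inf}.

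By Harris' inequality, $\EE[f1_J]=\EE[f'1_J]\ge\PP[J]\EE f'$. So the left side of \eqref{E:force} is at most $\mathrm{Cov}(f,1_J)=\EE[(f-f^{(I)})1_J]$, where all variables in $I$ are resampled. Resampling them one at a time yields \eqref{E:force}.
\end{proof}

We will also apply this lemma conditionally on additional independent randomness, and then average.

\section{Upper bound}\label{S:ub}

\begin{proof}[Proof of Theorem \ref{T:ub}]
It is enough to show that
\begin{equation}\label{E:ubstep}
\theta(h)\le e^{-N}\quad\text{implies}\quad\theta(h+6N^{-2})\le e^{-2N}.
\end{equation}
Iterating with $N,2N,4N,\dots$ then gives $\theta(h+8N^{-2})=0$.

Take $L$ from Lemma \ref{L:range}. Let $n$ be so large that $1-\EE\exp(-|\cC^h(o)|/n)\le2e^{-N}$, and mark the vertices of $B_n$ independently with probability $1-e^{-1/n}$. Fix $u\ge h$. Let $f=1\{|\cC^u(o)|\ge n\}$, and let $f'$ be the indicator that $o$ is joined to a mark within $B_n$ at level $u$. Any given vertex is joined to a mark with probability at most $2e^{-N}$. Hence
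\[
\mathrm{Cov}(f,f')\ge(1-e^{-1}-2e^{-N})\,\theta_n(u)\ge\theta_n(u)/2.
\]

As independent coordinates we take the $Z_i$, the marks, and the whole vector $\psi=\psi^L|_{B_n}$. The two-function OSSS inequality \cite{OSSS}, whose proof applies to any finite product of probability spaces, states that $\mathrm{Cov}(f,f')\le\sum_i\rho_i\Inf_i(f)$. Here $\rho_i$ is the probability that a given decision tree for $f'$ reveals coordinate $i$. Our tree reveals $\psi$ and the marks, and then explores the clusters of the marks. At each vertex $x$ found, it reveals the variables located in $B_{L+1}(x)$. Thus each $Z_i$ is revealed with probability at most $2e^{-N}|B_{L+1}|\le e^{-N/2}$.

The marks have no influence on $f$. To bound the influence of $\psi$, write it as a linear image of a standard Gaussian vector. Moving that vector by a distance $s$ changes each $\psi_x$ by at most $\sigma_Ls$. With $p=\EE[f\,|\,\varphi^L]$, the Gaussian isoperimetric inequality \cite{Le} and Fatou's lemma therefore give
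\[
\sigma_L|\theta_n'(u)|\ge\EE[\mathsf I(p)]\ge\EE[p(1-p)]=\Inf_\psi(f)/2.
\]
Together with \eqref{E:inf}, this yields
\[
\theta_n(u)/2\le(2N^{-3}+4\Delta Le^{-N/2})\,|\theta_n'(u)|\le3N^{-3}|\theta_n'(u)|.
\]
So $\theta_n(h+6N^{-2})\le e^{-N}\theta_n(h)$, and \eqref{E:ubstep} follows as $n\to\infty$.
\end{proof}

\section{Lower bound}\label{S:lb}

Let $n$ be a large integer and $N=\log n$. Take $L$ from Lemma \ref{L:range}, and set
\begin{equation}\label{E:par}
\begin{gathered}
\eps=N^{-1/30},\qquad\vartheta=e^{-N^{1/30}},\qquad\lambda_0=e^{-N^{1/10}},\qquad k=\lceil e^{N^{1/5}}\rceil,\\
\ell=2L+2,\qquad K=\min\{r:|B_r|\ge e^{2\sqrt N}\}.
\end{gathered}
\end{equation}
Note that $|B_K|\le Ce^{2\sqrt N}$. Until Subsection \ref{S:end} we work with $\varphi^L$ only. In the first two subsections, $h$ is a level such that
\begin{equation}\label{E:hyp}
\PP[|\cC_L^h(o)|\ge n]\ge\vartheta/2.
\end{equation}

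\subsection{Large balls meet large clusters}

\begin{lemma}\label{L:boost}
If $G$ is unimodular and \eqref{E:hyp} holds, then $\PP[|\cC_L^{h-\eps}(B_K)|<n]\le k^{-3}$.
\end{lemma}

\begin{proof}
Let $T_x$ be the maximum of $\min_A\varphi^L$ over connected sets $A\ni x$ with $n$ vertices. Thus $|\cC_L^u(x)|\ge n$ if and only if $T_x\ge u$. The values of $\varphi^L$ are a.s.\ distinct, so $T_x=\varphi^L_{s(x)}$ for a unique vertex $s(x)$. By mass transport, $\EE|s^{-1}(z)|=1$ for every $z$.

Let $m=\lfloor\vartheta|B_K|/4\rfloor\ge e^{\sqrt N}$, and let $f$ be the average of the $m$ largest terms of $(T_x)_{x\in B_K}$. By \eqref{E:hyp}, $\PP[f\ge h]\ge\vartheta/4$. We show that $f$ is concentrated.

The function $f$ is Lipschitz and piecewise linear in finitely many values of $\varphi^L$. Its gradient $\mu$ is a.s.\ a probability vector with $\mu(z)\le|s^{-1}(z)|/m$. For a variable $Z_i$ in the family $Z^t$, we have $\partial_if=\sum_z\mu(z)A_t(z,i)\ge0$. The bounds on the column and row sums of $A_t$, and Jensen's inequality, give
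\[
\EE[\partial_if]\le1/m,\qquad\sum_{i\text{ in }Z^t}\partial_if\le\Delta,\qquad\sum_{i\text{ in }Z^t}(\partial_if)^2\le q_t.
\]
Hence the event $E_i=\{\partial_if>m^{-1/2}\}$ has probability at most $m^{-1/2}$, and
\begin{equation}\label{E:grad}
\sum_i(\partial_if)^2\le C,\qquad\sum_i(\partial_if)^21_{E_i^c}\le\sum_t\min(\Delta m^{-1/2},q_t)\le Cm^{-1/6}.
\end{equation}

Let $(\mathsf P_s)$ be the Ornstein--Uhlenbeck semigroup. For a smooth Lipschitz function $w:\mathbb R\to\mathbb R$,
\[
\mathrm{Var}(w(f))=2\int_0^\infty e^{-2s}\sum_i\|\mathsf P_s(w'(f)\,\partial_if)\|_2^2\,ds.
\]
We split $w'(f)\partial_if$ according to $E_i$. On $E_i^c$ we use that $\mathsf P_s$ is a contraction. For a function $\xi$ supported on $E_i$, hypercontractivity and H\"older's inequality give
\[
\|\mathsf P_s\xi\|_2^2\le\|\xi\|_{1+e^{-2s}}^2\le m^{-(\tanh s)/2}\|\xi\|_2^2.
\]
With \eqref{E:grad}, we obtain $\mathrm{Var}(w(f))\le C(\log m)^{-1}\EE[w'(f)^2]$. This Poincar\'e inequality for the law of $f$ implies exponential concentration \cite[Section 3.1]{Le}:
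\[
\PP[|f-\EE f|\ge\eps/2]\le Ce^{-c\eps\sqrt{\log m}}\le Ce^{-cN^{13/60}}\le k^{-3}<\vartheta/4.
\]
It follows that $\EE f\ge h-\eps/2$, and then that $\PP[f<h-\eps]\le k^{-3}$. Since $\max_{x\in B_K}T_x\ge f$, the lemma is proved.
\end{proof}

\subsection{Local connections and removal of links}

\begin{lemma}\label{L:conn}
If \eqref{E:hyp} holds, there is $R\ge\ell$ with $|B_{2R}|\le e^{CN^{1/15}}$ such that, whenever $d(x,y)\le\ell$,
\[
\PP[\text{$x$ is joined to $y$ within $B_R(x)$ at level $h-\eps$}]\ge e^{-CN^{1/15}}.
\]
\end{lemma}

\begin{proof}
By \eqref{E:hyp}, $\PP[\varphi_o^L\ge h]\ge\vartheta/2$. In case (a) of Lemma \ref{L:range}, take $R=\ell$. A geodesic from $x$ to $y$ is open with probability at least $(\vartheta/2)^{\ell+1}$, which suffices.

In case (b), let $a=\lfloor N^{1/30}\rfloor$, $R_0=a^{420}\ge\ell$ and $h_j=h-j\eps/420$. For $0\le j\le420$, we find $R_j\in[R_0,e^{C(j)N^{1/15}}]$ such that
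\begin{equation}\label{E:ind}
\PP[\text{$x$ is joined to $y$ within $B_{R_j}(x)$ at level $h_j$}]\ge\vartheta^2/8\quad\text{if }d(x,y)\le a^j.
\end{equation}
The case $j=420$ proves the lemma, and the case $j=0$ follows from Harris' inequality.

Assume \eqref{E:ind} for some $j<420$. Let $s\in[2R_j,n]$ be an integer, to be chosen below. By the polynomial bound in (b), there is an integer $r\in[2s,s^2]$ with $|B_{2r}|\le C|B_r|$. Suppose that \eqref{E:ind} fails for $j+1$ with $R_{j+1}=3r$. By transitivity, each $x\in B_r$ then has a partner $y$, with $d(x,y)\le a^{j+1}$, to which it is joined within $B_{2r}$ with probability less than $\vartheta^2/8$ at every level $u\ge h_{j+1}$.

Fix $u\in[h_{j+1},h_j]$. Let $f=-\sum_A\min(|A|,s)$, where $A$ runs over the clusters at level $u$ of the graph induced on $B_{2r}$. This is an increasing function with values in $[-|B_{2r}|,0]$. For $x\in B_r$, let $f_x\ge f$ be the same function computed after adding an edge from $x$ to its partner $y$. By \eqref{E:hyp} and Harris' inequality, $x$ and $y$ lie in distinct clusters of $B_{2r}$, both of size at least $s$, with probability at least $\vartheta^2/4-\vartheta^2/8$. Therefore $\EE[f_x-f]\ge s\vartheta^2/8$.

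Let $J_x$ be the event that $x$ is joined to $y$ within $B_{2R_j}(x)\subset B_{2r}$ at level $u$. Chaining \eqref{E:ind} along a geodesic gives $\PP[J_x]\ge(\vartheta^2/8)^a$. The event $J_x$ is determined by the variables located in $B_{3R_j}(x)$, and $f_x=f$ on $J_x$. Summing \eqref{E:force} over $x\in B_r$ and using \eqref{E:inf}, we get
\[
(\vartheta^2/8)^{a+1}s\,|B_r|\le4\Delta L\,|B_{3R_j}|\,|\partial_u\EE f|.
\]
Integration over $u\in[h_{j+1},h_j]$ yields
\[
s\le C\eps^{-1}L\,|B_{3R_j}|\,(8/\vartheta^2)^{a+1}\le e^{C'(j)N^{1/15}},
\]
with $C'(j)$ independent of $s$. Choose $s$ to be the least integer exceeding both this bound and $2R_j$. It is smaller than $n$, and we reach a contradiction. So \eqref{E:ind} holds for $j+1$, with $R_{j+1}=3r\le3s^2$.
\end{proof}

We now enlarge the model. The edges of $G$ which are open for $\varphi^L$ at the level under consideration are called \emph{real}. In addition, every pair $\{x,y\}$ with $0<d(x,y)\le\ell$ carries a \emph{link}, which is open with probability $\lambda$, independently of everything else. For finite non-empty $O$, let $X$ be the set of vertices joined to $O$ by real edges at level $u$ and open links. Define
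\begin{equation}
U_O(u,\lambda,\gamma)=\EE[e^{-\gamma|X|}],\qquad\gamma>0.
\end{equation}
This function is non-decreasing in $u$, and non-increasing in $\lambda$ and $\gamma$. It is $C^1$ in $(\lambda,\gamma)\in(0,\frac12)\times(0,\infty)$. Indeed, for finite $A$ we have $|\partial_\lambda\PP[X=A]|\le\lambda^{-1}|A||B_\ell|\,\PP[X=A]$, so the series $\sum_A\PP[X=A]e^{-\gamma|A|}$ can be differentiated term by term.

\begin{lemma}\label{L:remove}
If \eqref{E:hyp} holds, then for all $u\le h-\eps$, $\gamma>0$ and finite $O$,
\[
U_O(u-\lambda_0^{1/2},0,\gamma)\le U_O(u,2\lambda_0,\gamma).
\]
\end{lemma}

\begin{proof}
Let $f=1-\exp(-\gamma\min(|X|,M))$, which depends on finitely many vertices and links. Let $f_{xy}$ be its value when the link $\{x,y\}$ is forced open. We apply \eqref{E:force} conditionally on the links, with $f'=f_{xy}$ and with $J$ the event that $x$ and $y$ are joined by real edges within $B_R(x)$, where $R$ comes from Lemma \ref{L:conn}. Each $Z_i$ is involved for at most $|B_{2R}|^2$ links. So at all levels $u\le h-\eps$, and for $\lambda\le1/2$,
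\[
\partial_\lambda\EE f=\frac1{1-\lambda}\sum_{\{x,y\}}\EE[f_{xy}-f]\le e^{CN^{1/15}}|\partial_u\EE f|\le\tfrac12\lambda_0^{-1/2}|\partial_u\EE f|.
\]
Hence $\EE f$ does not decrease along the segment from $(u,2\lambda_0)$ to $(u-\lambda_0^{1/2},0)$. Now let $M\to\infty$.
\end{proof}

\subsection{Bringing two clusters into contact}

Fix $O$, a level $u$, $\lambda\in[\lambda_0,2\lambda_0]$ and $\gamma>0$. Mark each vertex independently with probability $1-e^{-\gamma}$. We regard a mark at $x$ as an open \emph{ghost edge} from $x$ to a new vertex $\gh$. Links and ghost edges are called \emph{extra edges}. Let $Y\subset V$ be the set of vertices joined to $\gh$, and put
\[
W=X\cup Y,\qquad F=\{X\cap Y=\emptyset\},
\]
so that $\PP[F]=U_O(u,\lambda,\gamma)$. For $A,B\subset V$, let
\begin{equation}
D(A,B)=F\cap\{A\cap X\ne\emptyset,\ B\cap Y\ne\emptyset\},\qquad H(A,B)=\PP[D(A,B)].
\end{equation}
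We abbreviate $\cC(S)=\cC_L^u(S)$ and $\delta(S)=U_S(u,0,\gamma)$. Both involve real edges only, which will be essential.

Take an independent copy of the marks, the \emph{fresh} marks. We call an extra edge \emph{available} if it is a link, or if it is the ghost edge of a freshly marked vertex. If $S\cap W=\emptyset$, an \emph{exit} of $S$ is an available extra edge from a vertex of $\cC(S)$ to $W\cup\{\gh\}$. An exit is necessarily closed. It leads either to $X$ or to $Y\cup\{\gh\}$.

\begin{lemma}\label{L:exit}
For every finite $S$, conditionally on $(X,Y)$, the probability that $S$ meets $W$ or has an exit is at least $1-\delta(S)$.
\end{lemma}

\begin{proof}
Reveal the links and the marks. Then explore the clusters of $O$ and of the marked vertices, one vertex at a time, so that every vertex of $W$ is eventually treated. When treating $x$, reveal the variables $Z_i$ located in $B_{L+1}(x)$, which determine the real edges at $x$. This exploration determines $(X,Y)$.

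Replace all revealed variables $Z_i$ by independent copies. After finitely many steps, the resulting family is i.i.d.\ and independent of what has been revealed. Each coordinate changes at most once, so this remains true in the limit. We obtain a copy $\widetilde\varphi^L$ of $\varphi^L$ which is independent of $(X,Y)$. The two fields have the same real edges at every vertex $x$ with $d(x,W)>\ell$.

With conditional probability $1-\delta(S)$, a real path for $\widetilde\varphi^L$ joins $S$ to a fresh mark. Follow it until it comes within distance $\ell$ of $W$, or until it ends. The portion traversed is also real for $\varphi^L$, so the stopping vertex belongs to $\cC(S)$. Unless $S$ meets $W$, an exit starts at this vertex.
\end{proof}

We will open exits, using two observations. Write $\omega^e$ for the configuration with the extra edge $e$ forced open. For every event $\mathcal E$ not involving the fresh marks,
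\begin{equation}\label{E:open}
\PP[e\text{ closed and available},\ \omega^e\in\mathcal E]\le\lambda^{-1}\PP[e\text{ open},\ \mathcal E].
\end{equation}
Indeed, the ratio of the two probabilities is $(1-\lambda)/\lambda$ for a link and $e^{-\gamma}$ for a ghost edge. The same holds for two distinct edges, with $\lambda^{-2}$.

Next, for $S\subset V$ and $T\subset V\cup\{\gh\}$, call an extra edge a \emph{gate} for $(S,T)$ if it is open, has an endpoint in $\cC(S)$, and is pivotal for the connection of $S$ to $T$. Then
\begin{equation}\label{E:gate}
\text{there is at most one gate for $(S,T)$.}
\end{equation}
To see this, stop an open path from $T$ to $S$ at its first visit to $\cC(S)$, and continue to $S$ along real edges. The new path uses at most one extra edge with an endpoint in $\cC(S)$.

\begin{lemma}\label{L:chain}
{\rm(i)} Let $x,y,z\in V$, and let $D$ be either $D(x,y)$ or $F\cap\{x\in X\}$. Then
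\begin{equation}\label{E:one}
(1-\delta(z))\,\PP[D]\le2\lambda^{-1}\,\PP[D,\ z\in W].
\end{equation}
{\rm(ii)} Let $S_0,\dots,S_m$ be finite sets with $m\ge1$ and $\sum_{0<i<m}\delta(S_i)\le1/2$. Then
\begin{equation}\label{E:chain}
H(S_0,S_m)\le8m\lambda^{-2}\sum_{j=0}^{m-1}H(S_j,S_{j+1}).
\end{equation}
\end{lemma}

\begin{proof}
(i) By Lemma \ref{L:exit}, the left side is at most
\[
\PP[D,\ z\in W]+\sum_e\PP[D,\ e\text{ is an exit of }\{z\}].
\]
Opening an exit $e$ adds the cluster of $z$ to exactly one of $X$ and $Y$. In the new configuration $D$ still occurs, $z\in W$, and $e$ is a gate for $(\{z\},O\cup\{\gh\})$. By \eqref{E:open} and \eqref{E:gate}, the sum is at most $\lambda^{-1}\PP[D,\ z\in W]$.

(ii) By Lemma \ref{L:exit}, with probability at least $H(S_0,S_m)/2$, the event $D(S_0,S_m)$ occurs and every $S_i$ meets $W$ or has an exit. On this event, select an exit $e_i$ for each $S_i$ which misses $W$. Let $\mathcal K_i$ be the cluster of its starting vertex, formed with both real edges and open links. It meets $S_i$ and is disjoint from $W$.

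We color the indices. Index $0$ is red and index $m$ is blue. An index $0<i<m$ is red if
\begin{itemize}
\item $S_i$ meets $X$, or
\item $S_i$ misses $W$, and $\mathcal K_i=\mathcal K_{i'}$ for some $i'$ such that $e_{i'}$ leads to $X$.
\end{itemize}
All other indices are blue. For a blue index $i$, either $S_i$ meets $Y$, or $S_i$ misses $W$ and $e_i$ leads to $Y\cup\{\gh\}$.

There is a red index $j$ such that $j+1$ is blue. If $S_j$ misses $W$, open an exit $e_{i'}$ leading to $X$ with $\mathcal K_{i'}=\mathcal K_j$. If $S_{j+1}$ misses $W$, open $e_{j+1}$. When both operations take place, $\mathcal K_j\ne\mathcal K_{j+1}$, because $j+1$ is blue. So in every case the new configuration belongs to $D(S_j,S_{j+1})$. Moreover, $e_{i'}$ (if opened) is a gate for $(S_{i'},O)$, and $e_{j+1}$ (if opened) is a gate for $(S_{j+1},\{\gh\})$.

We sum over $j$, over which operations take place, over $i'$, and over the opened edges. By \eqref{E:open} and \eqref{E:gate},
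\[
\tfrac12H(S_0,S_m)\le\sum_{j=0}^{m-1}(1+m\lambda^{-1})(1+\lambda^{-1})\,H(S_j,S_{j+1}),
\]
which implies \eqref{E:chain}.
\end{proof}

Iterating Lemma \ref{L:chain} along paths gives the differential inequality we need.

\begin{proposition}\label{P:diff} $(\lambda_0\le\lambda\le2\lambda_0,\ n^{-3}/2\le\gamma\le N^4/n)$
Suppose that $\delta(o)\le1-\vartheta/8$ and, if $G$ is unimodular, that $\delta(B_K)\le1/(2k)$. Then, for every finite $O$,
\begin{equation}\label{E:diff}
|\partial_\gamma U_O(u,\lambda,\gamma)|\le\gamma^{-3/4}\,|\partial_\lambda U_O(u,\lambda,\gamma)|+e^{-N^3}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi=|\partial_\gamma U_O|=\EE[|X|1_F]$ and $\Sigma=\sum_{x\sim y}H(x,y)$, the sum being over oriented edges of $G$. For $x\sim y$, the events $D(x,y)$ and $D(y,x)$ are disjoint, and on each of them the link $\{x,y\}$ is pivotal for $F$. Russo's formula, applied to finite sets of links, gives $\Sigma\le|\partial_\lambda U_O|$.

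Put $\kappa=16/(\lambda_0\vartheta)\le e^{2N^{1/10}}$. By \eqref{E:one}, $H(x,y)\le\kappa(H(x,z)+H(z,y))$ for all $x,y,z$. Hence, for every path $(\pi_0,\dots,\pi_m)$ in $G$ with $m\le r$,
\begin{equation}\label{E:weak}
H(\pi_0,\pi_m)\le\kappa^{\lceil\log_2r\rceil}\sum_{i<m}H(\pi_i,\pi_{i+1}).
\end{equation}

\emph{Choice of paths.} Let $v=2\kappa N^4/\gamma$. From each $x\in V$ we start an auxiliary random path with at most $r$ steps, whose endpoint we call $y(x)$.

If $G$ is not unimodular, it is a simple random walk with $r=\lceil C\log v\rceil$ steps. If $G$ is unimodular, $r$ is minimal with $|B_r|\ge v$, so that $r\le Cv^{1/3}$ by \eqref{E:cubic}. The path is then a uniform geodesic to a uniform point of $B_r(x)$.

In both cases, $y(x)$ takes any given value with probability at most $1/v$; for the walk this is \eqref{E:nonuni}. Also, the expected number of traversals of a given oriented edge, summed over $x$, is at most $r$. This follows from the symmetry of $P$ in the first case, and from mass transport in the second.

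Let $\Theta=\sum_x\mathbf E[H(x,y(x))]$, where $\mathbf E$ averages over the paths. Apply \eqref{E:one} with $D=F\cap\{x\in X\}$ and $z=y(x)$, and sum over $x$. This gives
\[
\chi\le\kappa v^{-1}\EE[|X|^21_F]+\kappa\Theta.
\]
Splitting according to whether $|X|\le N^4/\gamma$, we find
\[
\EE[|X|^21_F]=\EE[|X|^2e^{-\gamma|X|}]\le N^4\gamma^{-1}\chi+N^8\gamma^{-2}e^{-N^4}.
\]
Therefore $\chi\le2\kappa\Theta+e^{-N^3}$, and it remains to show that $2\kappa\Theta\le\gamma^{-3/4}\Sigma$.

\emph{The non-unimodular case.} Here $r\le CN$. By \eqref{E:weak},
\[
\Theta\le r\kappa^{\lceil\log_2r\rceil}\Sigma\le e^{CN^{1/10}\log N}\Sigma,
\]
which is more than enough.

\emph{The unimodular case.} Write $S_x=B_K(x)$. A path with at most $k^j$ steps splits into at most $k$ paths with at most $k^{j-1}$ steps each. So \eqref{E:chain} gives, for every path with $1\le m\le r$ steps,
\[
H(\pi_0,\pi_m)\le H(S_{\pi_0},S_{\pi_m})\le(8k\lambda_0^{-2})^{\lceil\log_kr\rceil}\sum_{i<m}H(S_{\pi_i},S_{\pi_{i+1}}).
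\]
Since $8\lambda_0^{-2}\le k^{3N^{-1/10}}$ and $\log r\le CN$, the prefactor is at most $re^{CN^{9/10}}$. Paths with no steps contribute nothing, as $H(x,x)=0$. Thus
\[
\Theta\le r^2e^{CN^{9/10}}\sum_{x\sim y}H(S_x,S_y).
\]
Next, $H(S_x,S_y)\le\sum_{x'\in S_x,\,y'\in S_y}H(x',y')$. For $x\sim y$, join $x'$ to $y'$ by a simple path in $S_x\cup S_y$ and use \eqref{E:weak}. A given edge lies in $S_x\cup S_y$ for at most $2\Delta|B_K|$ oriented edges $(x,y)$. Hence
\[
\sum_{x\sim y}H(S_x,S_y)\le2\Delta|B_K|^3\,\kappa^{\lceil\log_2(2|B_K|)\rceil}\,\Sigma\le e^{CN^{3/5}}\Sigma.
\]
As $r^2\le Cv^{2/3}$, we conclude that $2\kappa\Theta\le\gamma^{-2/3}e^{CN^{9/10}}\Sigma\le\gamma^{-3/4}\Sigma$. The last step uses $\gamma\le N^4e^{-N}$.
\end{proof}

\subsection{D\'enouement}\label{S:end}

We return to the full field and pass from size $n$ to size $n^2$.

\begin{proposition}\label{P:step} $(n\ge C)$
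If $\theta_n(h)\ge\vartheta$, then for every finite non-empty $O$,
\begin{equation}\label{E:step}
\PP[|\cC^{h-4\eps}(O)|<n^2]\le e^{1/n}\,\PP[|\cC^h(O)|<n]+e^{-2N^2}.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{L:trunc}, \eqref{E:hyp} holds at level $h-\eps$. Put
\[
u_j=h-2\eps-j\lambda_0^{1/2},\qquad\gamma_j=2^{-j}N^4/n,
\]
and let $j_*\le3N$ be the first index with $\gamma_{j_*}\le n^{-3}$. We claim that, for all $j\le j_*$ and all $O$,
\begin{equation}\label{E:claim}
U_O(u_j,0,\gamma_j)\le\PP[|\cC_L^{u_0}(O)|<n]+(j+1)e^{-N^3}.
\end{equation}
For $j=0$ this holds because $\gamma_0n=N^4$.

Assume \eqref{E:claim} for some $j<j_*$. Taking $O=\{o\}$ gives $U_o(u_j,0,\gamma_j)\le1-\vartheta/4$. If $G$ is unimodular, taking $O=B_K$ and using Lemma \ref{L:boost} gives $U_{B_K}(u_j,0,\gamma_j)\le(2k)^{-2}$. By the Cauchy--Schwarz inequality, $U_S(u_j,0,\gamma)\le U_S(u_j,0,\gamma_j)^{1/2}$ for $\gamma\ge\gamma_j/2$. So Proposition \ref{P:diff} applies at level $u_j$ for all $\gamma\in[\gamma_{j+1},\gamma_j]$.

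Move $(\lambda,\gamma)$ linearly, in unit time, from $(\lambda_0,\gamma_j)$ to $(2\lambda_0,\gamma_{j+1})$. By \eqref{E:diff}, the time derivative of $U_O$ is at most
\[
(\gamma_{j+1}^{1/4}-\lambda_0)\,|\partial_\lambda U_O|+e^{-N^3}\le e^{-N^3}.
\]
With Lemma \ref{L:remove}, we obtain
\[
U_O(u_{j+1},0,\gamma_{j+1})\le U_O(u_j,2\lambda_0,\gamma_{j+1})\le U_O(u_j,0,\gamma_j)+e^{-N^3}.
\]
This proves \eqref{E:claim}.

Finally, $u_{j_*}\ge h-3\eps$ and $\gamma_{j_*}n^2\le1/n$. Hence
\[
\PP[|\cC_L^{h-3\eps}(O)|<n^2]\le e^{1/n}\,U_O(u_{j_*},0,\gamma_{j_*}).
\]
Inserting \eqref{E:claim}, and applying Lemma \ref{L:trunc} on both sides, gives \eqref{E:step}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:lb}]
Let $n_j=n^{2^j}$, and let $N_j,\eps_j,\vartheta_j$ be the corresponding parameters in \eqref{E:par}. Put $h_0=h$ and $h_{j+1}=h_j-4\eps_j$. Since $4/(1-2^{-1/30})<200$, all $h_j$ exceed $h'$.

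If $\theta_{n_j}(h_j)\ge\vartheta_j$, then \eqref{E:step} with $O=\{o\}$ gives $\theta_{n_{j+1}}(h_{j+1})\ge\vartheta_j-3/n_j\ge\vartheta_{j+1}$. Hence Proposition \ref{P:step} applies for every $j$. Iterating it, we find
\[
\PP[|\cC^{h'}(O)|<n_j]\le\PP[|\cC^{h_j}(O)|<n_j]\le e^{2/n}\,\PP[|\cC^h(O)|<n]+e^{-N^2}.
\]
Letting $j\to\infty$ proves \eqref{E:lb}. For $O=\{o\}$ it gives
\begin{equation}\label{E:theta}
\theta(h')\ge\theta_n(h)-3/n>0,
\end{equation}
so $h_*\ge h'$.
\end{proof}

Theorems \ref{T:ub} and \ref{T:lb} show in particular that $h_*$ is finite.

\begin{proof}[Proof of Theorem \ref{T:loc}]
Let $n=\lfloor R/2\rfloor$, with $N,\eps,\vartheta$ as before, and take $L=\lfloor N^{13}\rfloor$ on both graphs. By \eqref{E:sigma}, $\sigma_L\le N^{-3}$ on both. The covariance of $\varphi^L$ on $B_n$ is $\frac12\sum_{t\le L}Q^t$, which is determined by $B_R$. Two applications of Lemma \ref{L:trunc} therefore give
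\[
\theta_n^{G'}(h-2\eps)\ge\theta^G(h)-2e^{-N^3}.
\]
If $\theta^G(h)\ge2\vartheta$, we may apply \eqref{E:theta} on $G'$. Consequently, for every $h$,
\[
\theta^{G'}(h-202\eps)\ge\theta^G(h)-2\vartheta,
\]
which proves the second assertion in \eqref{E:loc}.

Theorem \ref{T:ub}, applied with $\frac12N^{1/30}$ in place of $N$, shows that $\theta^G(h)>\vartheta^{1/2}>2\vartheta$ whenever $h<h_*(G)-32\eps^2$. Hence
\[
h_*(G')\ge h_*(G)-32\eps^2-202\eps\ge h_*(G)-\delta.
\]
Exchanging $G$ and $G'$ completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{E:disc}]
By Theorem \ref{T:ub}, $\theta(h_*-s/2)\ge c(s)$. Apply Theorem \ref{T:lb} at this level with $n=|O|$. The first term on the right of \eqref{E:lb} vanishes, and $h'\ge h_*-s$ once $n\ge C(s)$.
\end{proof}

\begin{remark}
1) The exponent $1/30$ is not optimized. Since $R_0$ depends on $\Delta$, Theorem \ref{T:loc} complements the asymptotics of \cite{DR}, in which the degree diverges, and does not contain them.

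\noindent 2) Each stage of the argument lowers the level. It therefore does not decide whether $\theta(h_*)=0$, even on $\mathbb Z^3$. Nor have we proved tail bounds for finite supercritical clusters. We expect that \eqref{E:disc} holds with $(\log|O|)^2$ replaced by a multiple of the capacity of $O$.
\end{remark}

\end{document}
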